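\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}_{d,\epsilon,p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

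\begin{document}
\title[Birational BAB for globally $F$-split varieties]{Weak and Birational BAB for Globally $F$-split Varieties of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that globally $F$-split $\epsilon$-lc log Fano varieties of any fixed dimension, in any fixed positive characteristic, have bounded anticanonical volume and are birationally bounded. We also prove $F$-split versions of Birkar's theorems on effective birationality of polarised log Calabi--Yau varieties and on log canonical thresholds of anticanonical systems. The proofs use neither resolution of singularities nor the minimal model program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, Birkar's solution of the BAB conjecture \cite{Bir19,Bir21} bounds the $\epsilon$-lc Fano varieties of each dimension. His proof needs resolution, vanishing theorems and the LMMP. In positive characteristic vanishing fails, and the other two are open beyond dimension three. Stigant \cite{Sti} proposed that boundedness be studied there for globally $F$-split varieties. He proved weak and birational forms of BAB for a class of $F$-split threefolds, leaving open the Fano varieties of Picard number one.

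We prove weak and birational BAB for $F$-split varieties in all dimensions. Given an integer $d\geq 1$, a real number $\epsilon>0$ and a prime $p$, let $\cS$ be the set of varieties $X$ such that
\begin{itemize}
\item $X$ is normal and projective of dimension $d$ over an algebraically closed field of characteristic $p$;
\item $X$ is globally $F$-split; and
\item there is an $\R$-divisor $B\geq 0$ with $(X,B)$ $\epsilon$-lc and $-(K_X+B)$ nef.
\end{itemize}

\begin{theorem}\label{Main}
Fix $d$, $\epsilon$ and $p$. The varieties $X\in\cS$ with $-K_X$ big are birationally bounded, and their volumes $\Vol(-K_X)$ are bounded above. In particular this holds for globally $F$-split varieties carrying an $\epsilon$-lc log Fano boundary.
\end{theorem}

Every prime is allowed, and there is no condition on the coefficients of $B$. The splitting need not be compatible with $B$, and $X$ need not be $F$-regular, even locally.

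Surfaces were treated in all characteristics by Alexeev \cite{Ale}. For threefolds, besides \cite{Sti}, Das \cite{Das} bounded the volume in the presence of a klt Calabi--Yau boundary with DCC coefficients. Recent preprints of J.~Liu \cite{Liu} and X.~Jiang \cite{Jia} prove BAB for threefolds in sufficiently large characteristic. The results we know of in arbitrary dimension assume a lower bound on some further invariant. Zhuang \cite{Zhu} assumes a large Seshadri constant, and Luo \cite{Luo} bounds globally $F$-regular Fano varieties whose global $F$-signature is bounded away from zero.

Stigant asks in \cite[Question 1.3]{Sti} whether globally $F$-regular $\epsilon$-klt log Fano varieties are bounded. Theorem~\ref{Main} answers the birational form of this question in each characteristic, under the weaker hypothesis of $F$-splitting. It also removes the exception in \cite[Theorem 1.1]{Sti}.

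\begin{corollary}\label{Threefolds}
Fix $0<\delta,\epsilon<1$ and a prime $p>\max\{7,2/\delta\}$. Consider the terminal, rationally chain connected, $F$-split projective threefolds in characteristic $p$ that admit a nonzero $\epsilon$-klt log Calabi--Yau boundary with coefficients greater than $\delta$. These are birationally bounded.
\end{corollary}

We deduce Theorem~\ref{Main} from two further results. The first is an $F$-split counterpart of the effective birationality theorems of \cite{Bir19,Bir23}. It does not require $-K_X$ to be big, so it applies to polarised Calabi--Yau varieties.

\begin{theorem}\label{Main2}
There is an integer $m=m(d,\epsilon,p)>0$ such that $|mD|$ defines a birational map for every $X\in\cS$ and every big Weil divisor $D$ on $X$.
\end{theorem}

The second is the $F$-split form of Ambro's conjecture, which was proved in characteristic zero in \cite{Bir21}.

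\begin{theorem}\label{Main3}
There is $\alpha=\alpha(d,\epsilon,p)>0$ with the following property. Suppose that $X\in\cS$, that $-K_X$ is big and that $0\leq\Gamma\sim_\Q-K_X$. Then $(X,\alpha\Gamma)$ is lc on the locus where $K_X$ is $\Q$-Cartier.
\end{theorem}

\begin{remark}
These results do not settle all of \cite[Question 1.3]{Sti}. Our constants are ineffective and may depend on $p$, and we obtain boundedness only up to birational equivalence. In dimension greater than three we do not bound the rationally chain connected log Calabi--Yau varieties for which $-K_X$ is not big.
\end{remark}

The proofs are by contradiction, and take place on the cone over $X$. In a sequence of counterexamples, the cones admit rational fibrations with bounded fibres. The limit of these fibres carries a valuation compatible with the splitting, and this compatibility forces it to be monomial. Diophantine approximation then produces a divisor violating the $\epsilon$-lc condition, much as in the toric case \cite{BB,LZ}.

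Sections~\ref{S-def} and~\ref{S-prelim} contain definitions and some identities in section rings. The fibrations are constructed in Section~\ref{S-fib} and the valuation in Section~\ref{S-val}. We prove Theorem~\ref{Main3} and the volume bound in Section~\ref{S-BAB}, and the remaining statements in Section~\ref{S-res}.

\section{Definitions}\label{S-def}

The prime $p$ is fixed throughout, and $q,Q$ denote powers of $p$. A product of additive subgroups of a field means the subgroup generated by products. For a field $\kappa$, however, $\kappa^q$ is the subfield of $q$th powers.

\subsection{MMP Singularities}
Valuations are real valued and trivial on the ground field. A \emph{divisorial} valuation is one of the form $v=a\ord_E$, where $a>0$ and $E$ is a prime divisor on some normal birational model. Its log discrepancy is
\[A_{X,B}(v)=a\,(1+a(E,X,B)).\]
A pair is \emph{$\epsilon$-lc} if $A_{X,B}(\ord_E)\geq\epsilon$ for all $E$. The same inequality then holds for every $\Z$-valued divisorial valuation.

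Weil divisors have integer coefficients. Such a divisor $D$ is \emph{big} if a multiple of it is linearly equivalent to the sum of an ample Cartier divisor and an effective divisor. We put $\Vol(D)=\limsup d!\,h^0(X,mD)/m^d$.

\subsection{$F$-Splittings and Valuations}
Let $L$ be a field with $[L:L^p]=p^n$, and let $q=p^e$. An additive map $\theta\colon L\to L$ is \emph{$p^{-e}$-linear} if $\theta(f^qg)=f\theta(g)$. We write $\theta\cdot g$ for the map $f\mapsto\theta(gf)$. If $\theta\neq0$, then every $p^{-e}$-linear map has this form.

Suppose that $L=k(X)$ with $X$ normal. By duality a nonzero $\theta$ determines a $\Q$-divisor $\Delta_\theta$ with $(q-1)(K_X+\Delta_\theta)\sim0$. Its formation commutes with crepant pullback, $\Delta_{\theta^j}=\Delta_\theta$, and
\begin{equation}\label{duality}
\theta\big(\cO_X(qN+(q-1)\Delta_\theta)\big)\subseteq\cO_X(N)
\end{equation}
for every Weil divisor $N$; see \cite{BS}. The variety $X$ is \emph{(globally) $F$-split} if there is a $p^{-1}$-linear map $\sigma$ with $\sigma(1)=1$ and $\Delta_\sigma\geq0$.

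The next definition follows Canton \cite{Can}.

\begin{definition}
For a nonzero $p^{-e}$-linear map $\theta$ and a valuation $v$ of $L$, put
\[A_\theta(v)=\sup_{\theta(f)\neq0}\frac{v(f)-q\,v(\theta(f))}{q-1}.\]
A $p$-basis $y=(y_1,\dots,y_n)$ of $L$ is \emph{adapted} to $v$ if $v(\sum a_\beta^py^\beta)=\min v(a_\beta^py^\beta)$ for all $a_\beta\in L$, where $\beta$ runs over $\{0,\dots,p-1\}^n$. We let $\theta_y$ be the map $\sum a_\beta^py^\beta\mapsto a_0$.
\end{definition}

\begin{lemma}\label{disc}
The following hold.
\begin{enumerate}
\item $A_{\theta\cdot g}(v)=A_\theta(v)-v(g)/(q-1)$, and $A_{\theta^j}(v)\leq A_\theta(v)$.
\item If $y$ is adapted to $v$, then $A_{\theta_y}(v)=0$.
\item If $L=k(X)$ and $v$ is divisorial, then $A_\theta(v)=A_{X,\Delta_\theta}(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two claims are immediate. For the third, let $y$ consist of a uniformiser and lifts of a $p$-basis of the residue field. Both sides vanish for $\theta=\theta_y^e$, and they change by the same amount when $\theta$ is replaced by $\theta\cdot g$.
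\end{proof}

\subsection{Boundedness}
A set of varieties is \emph{birationally bounded} if there is a projective morphism of schemes of finite type over $\Z$ such that each member is birational to a geometric fibre. Projective varieties of bounded dimension and degree are bounded \cite[Proposition 5.3]{Tan}. It is therefore enough to find on each member a divisor of bounded volume that defines a birational map.

We will argue with sequences indexed by $i\in\mathbb N$, and fix a nonprincipal ultrafilter on $\mathbb N$. A statement holds for \emph{almost all} $i$ if it holds on a set in the ultrafilter. A quantity is \emph{bounded} if one bound is valid for almost all $i$, and limits are taken along the ultrafilter. The ultraproduct of fields $\kappa_i$ is denoted $\kappa^*$. We often omit the index $i$.

\section{Preliminary Results}\label{S-prelim}

We begin with two results from the literature, and then turn to section rings.

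\begin{theorem}[\cite{vdDS}]\label{transfer}
Let $\fp\subseteq\kappa^*[T_1,\dots,T_m]$ be an ideal, and let $\fp_i\subseteq\kappa_i[T_1,\dots,T_m]$ be generated by the components of a finite set of generators. A polynomial $f$ lies in $\fp$ if and only if $f_i\in\fp_i$ for almost all $i$. The ideal $\fp$ is prime if and only if almost all $\fp_i$ are prime.
\end{theorem}

Applying this to maximal chains of primes shows that $\fp$ and almost all $\fp_i$ have the same height. Applying it to algebraic closures gives a second standard consequence. If a subscheme of $\mathbb A^m_\kappa$ is cut out by equations of degree at most $m$, then its geometric irreducible components are defined over an extension of $\kappa$ of degree bounded in terms of $m$.

\begin{theorem}[\cite{Cut}]\label{LU}
Let $\LL$ be a finitely generated extension of an arbitrary field $\kappa$. Let $u$ be a valuation of $\LL/\kappa$ whose rational rank and residual transcendence degree add up to $\trdeg_\kappa\LL$. Then $u$ dominates a regular local ring, essentially of finite type over $\kappa$ and with fraction field $\LL$, having a regular system of parameters whose values are linearly independent over $\Q$.
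\end{theorem}

The following notation is used for the rest of the paper. Take $X\in\cS$ over $k$, with boundary $B$ and splitting $\sigma$, and put $\Delta=\Delta_\sigma$. Let $D$ be a big Weil divisor, and set
\[K=k(X),\qquad L=K(z),\qquad n=d+1,\qquad R=\bigoplus_{m\geq0}H^0(X,mD)z^m.\]
Extend $\sigma$ to $L$ by sending $fz^m$ to $\sigma(f)z^{m/p}$ when $p\mid m$, and to zero otherwise. Let $w$ be the least integer such that the elements of $R$ of degree at most $w$ generate the field $L$. For a homogeneous element of degree $m$ write $|fz^m|=m/w$. For real $t$, let $R_t$ be the span of the homogeneous $f\in R$ with $|f|\leq t$. Thus $R_1$ generates $L$, no $R_t$ with $t<1$ does, and $\sigma(R_t)\subseteq R_{t/p}$.

Choose a $p$-basis $x_1,\dots,x_n$ of $L$ among the homogeneous elements of $R_1$. Let $\theta$ be the $p^{-1}$-linear map extracting the coefficient of $(x_1\cdots x_n)^{p-1}$, and write $\sigma=\theta\cdot J$. Then $\sigma^e=\theta^e\cdot J_q$, where $q=p^e$ and $J_q=J^{(q-1)/(p-1)}$. Consequently
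\begin{equation}\label{expand}
J_q\,f=\sum_{\beta\in\{0,\dots,q-1\}^n}\sigma^e(x^\beta f)^q\,x^{q-1-\beta}\qquad\text{for all }f\in L.
\end{equation}
Taking $f=1$ shows that $J$ is a nonzero homogeneous element of $R_{n(p-1)}$.

Put $M=3(n+1)p$ and $V=R_M$. Applying \eqref{expand} with $m\leq q\leq pm$ gives
\begin{equation}\label{generate}
J^{pm}R_m\subseteq V^{(n+2)pm}\qquad\text{for all integers }m\geq1.
\end{equation}
Let $Y=\Spec k[V]$, regarded as a subvariety of the affine space $\Spec\operatorname{Sym}V$. The dimension of this space may be very large, but the equations of $Y$ are controlled. The computation is modelled on subadditivity of test ideals \cite{HY}.

\begin{lemma}\label{equations}
Let $Y'$ be the scheme defined by all polynomials of degree at most $3n+3$ that vanish on $Y$. Then $Y$ is an irreducible component of $Y'$.
\end{lemma}
\begin{proof}
Choose a smooth closed point $\xi\in Y$ at which $J$ is a unit and the $x_j$ are \'etale coordinates. Then $\ord_\xi\sigma(g)\geq\ord_\xi(g)/p-n$ for $g\in\cO_{Y,\xi}$. Write $p=a+b$ with integers $a,b\in[p/3,2p/3]$. For $g\in V$, apply \eqref{expand} to $g^a$ with $q=p$, multiply by $J^{p-1}g^b$, and apply $\sigma$. The result is
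\[Jg=\sum_\beta\sigma(x^\beta g^a)\,\sigma(x^{p-1-\beta}J^{p-1}g^b).\]
Every factor on the right lies in $R_{2M/3+np}\subseteq V$. If $\ord_\xi g\geq3n+3$, then every factor vanishes at $\xi$.

Given $f\in V$, take $g=f-P(x)$, where $P$ is the Taylor polynomial of $f$ of order $3n+2$. The identity becomes an equation of $Y$ of degree at most $3n+3$, whose differential at $\xi$ is $J(\xi)(df-dP(x))$. Hence $dx_1,\dots,dx_n$ span the cotangent space of $Y'$ at $\xi$. As $\dim Y=n$, the lemma follows.
\end{proof}

\begin{definition}
An element $g=g_0z^m$, with $g_0\in K^\times$ and $m\in\Z$, is \emph{$q$-admissible} if
\[\dv(g_0)+mD+(q-1)\Delta\geq0.\]
\end{definition}

The $1$-admissible elements are the nonzero homogeneous elements of $R$, and multiplying by them preserves $q$-admissibility. By \eqref{duality}, if $g$ is $p^eq$-admissible then $\sigma^e(g)$ is zero or $q$-admissible. In particular, for $q=p^e$ and $q$-admissible $g$, the map $\sigma^e\cdot g$ preserves $R$. Then $J_qg\in R$ by \eqref{expand}.

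The $\epsilon$-lc hypothesis enters through the next lemma.

\begin{lemma}\label{boundary}
Let $E$ be a $\Z$-valued divisorial valuation of $L$ with $A_\sigma(E)=0$, and suppose that $E$ is nontrivial on $K$. Then for every $q$ there is a $q$-admissible $g$ with $0\leq|g|\leq n+1$ and
\[E(g)\leq-\frac{\epsilon q}{2}+|E(J)|+\sum_j|E(x_j)|.\]
\end{lemma}
\begin{proof}
The restriction $v=E|_K$ is divisorial and $\Z$-valued, so $A_{X,B}(v)\geq\epsilon$. By Lemma~\ref{disc} we also have $A_{X,\Delta}(v)\leq A_\sigma(E)=0$.

Choose a homogeneous $h\in R$ whose divisor on $X$ dominates an effective ample Cartier divisor $H$. Take a rational $\tau>0$ with $\tau|h|<1/q$ and $\tau E(h)<\epsilon/4$. The divisor $\Delta-B\equiv-(K_X+B)$ is nef. So there is a $\Q$-divisor $B'\geq0$ close to $B$ such that $K_X+B'$ is $\Q$-Cartier, $\Delta-B'+\tau H$ is ample, and $A_{X,B'}(v)\geq3\epsilon/4$.

For sufficiently divisible $l$, choose a section $f\in K$ of $l(\Delta-B'+\tau H)$ that does not vanish on the centre of $v$. Then
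\[v(f)\leq-l\,v(\Delta-B')\leq-3l\epsilon/4,\qquad \dv(f)\geq-l(\Delta+\tau H).\]
Hence $g_Q=f^{\lfloor(Q-1)/l\rfloor}h^{\lceil\tau Q\rceil}$ is $Q$-admissible. For large $Q=p^eq$ it satisfies $|g_Q|\leq Q/q$ and $E(g_Q)\leq-\epsilon Q/2$.

The nonzero elements $\sigma^e(x^\beta g_Q)$, with $\beta\in\{0,\dots,p^e-1\}^n$, are $q$-admissible and satisfy $0\leq|\cdot|\leq n+1$. Let $g$ be one on which $E$ is smallest. The required inequality follows by taking valuations in \eqref{expand}, applied to $g_Q$ and $\sigma^e$.
\end{proof}

\section{Fibrations with Bounded Fibres}\label{S-fib}

We now take a sequence $X_i\in\cS$ with big Weil divisors $D_i$, and attach to each term the data of Section~\ref{S-prelim}. Our goal is to fibre the cone $Y$ with bounded fibres, in such a way that the polarisation is very positive in the directions of the base. In characteristic zero such fibrations come from differentiating divisors of high multiplicity \cite{EKL,HK}. Here we use Lemma~\ref{equations}, which also controls inseparability.

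\begin{theorem}\label{fibration}
There are an integer $s\geq1$, a constant $C$, and intermediate fields $k_i\subseteq\kappa_i\subseteq L_i$ with $\trdeg_{\kappa_i}L_i=s$, such that the following hold.
\begin{enumerate}
\item For almost all $i$ we have $\dim_\kappa\kappa R_t\leq C(1+t)^s$ for all $t\geq0$.
\item There are nonzero $c_i\in L_i$ such that, for each fixed $q$ and almost all $i$,
\[c\,\kappa\subseteq\kappa^qR_{n+1}.\]
\end{enumerate}
\end{theorem}

The proof takes several steps. Let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree, and put $V_\Omega=V\otimes_k\Omega$. Call a point of $Y(\Omega)$ \emph{generic} if it lies over the generic point of $Y$. Call a sequence of subvarieties $Z\subseteq Y_\Omega$ \emph{small} if each contains a generic point and $\dim(V_\Omega|_Z)$ is bounded. Generic points are small. Fix a small $Z$ of the largest possible dimension $s\geq0$.

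Suppose that $W\subseteq V_\Omega$ has bounded codimension and vanishes on $Z$. Any component of its zero locus in $Y_\Omega$ that contains $Z$ is again small. Therefore
\begin{equation}\label{maximal}
Z\text{ is an irreducible component of the zero locus of }W.
\end{equation}
The equations $W=0$ define a linear space $\Lambda$ of bounded dimension. A generic point lies on no component of $Y'$ other than $Y$, so Lemma~\ref{equations} makes $Z$ a component of $Y'_\Omega\cap\Lambda$. By B\'ezout's theorem, $\deg Z$ is bounded.

Let $\kappa'\supseteq k$ be the field of definition of $Z$. Choose $\xi\in Z(\Omega)$ generic on $Z$ over $\kappa'$. It is a generic point of $Y$, so we may identify $L$ with $k(\xi)\subseteq\Omega$. Then $L'=\kappa'L$ is the function field of $Z$ over $\kappa'$, and $L'/\kappa'$ is a regular extension.

An element of $V_\Omega$ of order greater than $\deg Z$ at $\xi$ vanishes on $Z$. These elements form a subspace of bounded codimension defined over $L$. By \eqref{maximal} and the remark after Theorem~\ref{transfer}, there is a constant $b$ with $[L':L]\leq b$. In particular $r:=\trdeg_k\kappa'=n-s$.

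Let $(O,\fm)$ be the local ring of $Y_\Omega$ along $Z$. It is a localisation of $L\otimes_k\Omega$. Let $I'$ be the kernel of $\kappa'\otimes_k\Omega\to\Omega$. It generates a prime of $L'\otimes_k\Omega$, at which we localise to obtain a ring $O'$. The map $O\to O'$ is flat and local, with closed fibre of length at most $b$. Thus
\begin{equation}\label{compare}
I'^{\,b}O'\subseteq\fm O'\subseteq I'O'.
\end{equation}

\begin{lemma}\label{primary}
For each fixed $l\geq1$ and almost all $i$, the space $W_l=V_\Omega\cap\fm^l$ generates an $\fm$-primary ideal of $O$.
\end{lemma}
\begin{proof}
By \eqref{compare} and faithful flatness, $W_l$ contains the kernel of $V_\Omega\to O'/I'^{\,bl}O'$. The image of this map lies in the module over $(\kappa'\otimes_k\Omega)/I'^{\,bl}$ generated by a $\kappa'$-basis of $\kappa'V$. Its dimension is therefore at most $(bl)^r\dim(V_\Omega|_Z)$. So $W_l$ has bounded codimension, and \eqref{maximal} applies.
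\end{proof}

\begin{lemma}\label{descent}
The field $\kappa=\kappa'\cap L$ is algebraically closed in $L$ and contains $\kappa'^{\,q_0}$ for some power $q_0\leq b$ of $p$. It satisfies Theorem~\ref{fibration}(1).
\end{lemma}
\begin{proof}
Let $Z'$ be the image of $Z$ under an automorphism of $\Omega/L$. It contains $\xi$ and has the same degree as $Z$. Fix $l>\deg Z$. The elements of $W_l$ have order at least $l$ at $\xi$, so they vanish on $Z'$. But $W_l$ is defined over $\kappa'$, and $\xi$ is generic on $Z$ over $\kappa'$. By Lemma~\ref{primary}, $Z$ is then the only component of the zero locus of $W_l$ through $\xi$. Hence $Z'=Z$.

It follows that $L'/L$ is purely inseparable, which gives $q_0$. As $\kappa'$ is algebraically closed in $L'$, so is $\kappa$ in $L$. Finally, by \eqref{generate} and the usual bound for the Hilbert function of a variety,
\[\dim_\kappa\kappa R_m\leq q_0^r\dim_{\kappa'}\kappa'V^{(n+2)pm}\leq q_0^r\,\deg Z\,\binom{(n+2)pm+s}{s}.\qedhere\]
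\end{proof}

\begin{lemma}\label{positive}
Fix $\eta>0$. For almost all $i$, and all $Q$ sufficiently large depending on $i$, there is $a\in L^\times$ with $a\,\kappa\subseteq\kappa^QR_{\eta Q}$.
\end{lemma}
\begin{proof}
If $r=0$ then $\kappa=k$ and we take $a=1$. Assume $r>0$. Both $Z$ and $W_l$ are defined over the algebraic closure $\bar\kappa\subseteq\Omega$, so we may form $O$, $O'$ and $W_l$ with $\bar\kappa$ in place of $\Omega$.

Let $I\subseteq O$ be generated by the elements $h\otimes1-1\otimes h$ with $h\in\kappa$. Each of $I$ and $I'O'$ can be generated by $r$ elements, and $IO'$ contains the $q_0$th powers of the elements of $I'$. By \eqref{compare} and faithful flatness, $\fm^{rq_0}\subseteq I\subseteq\fm$. The ring $L\otimes_{\kappa^Q}\bar\kappa$ has only one prime, because $\kappa$ is algebraically closed in $L$. Therefore
\[O/I^{[Q]}=L\otimes_{\kappa^Q}\bar\kappa.\]

Fix an integer $l'>Mr/\eta$ and put $l=rq_0l'$, so that $W_l\subseteq I^{l'}$. Take a product of as many elements of $W_l$ as possible, perhaps none, that is nonzero in $O/I^{[Q]}$. It has fewer than $rQ/l'$ factors, since $I^{rQ}\subseteq I^{[Q]}$. It is annihilated by $W_l$, and hence, by Lemma~\ref{primary}, by a power $\fm^j$ with $j$ independent of $Q$.

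Choose $t_0$, independent of $Q$, so that $R_{t_0}\otimes\bar\kappa$ contains generators of $\fm$. Multiplying by fewer than $j$ of them, we reach a nonzero $g\in O/I^{[Q]}$ annihilated by $\fm$. It comes from $R_t\otimes\bar\kappa$, where $t=MrQ/l'+jt_0$. For large $Q$ we have $t\leq\eta Q$.

Choose a $\kappa^Q$-linear map $\pi\colon\bar\kappa\to\kappa^Q$ with $a:=(1\otimes\pi)(g)\neq0$. Since $Ig=0$, every $h\in\kappa$ satisfies
\[ha=(1\otimes\pi)\big((1\otimes h)g\big)\in\kappa^QR_t.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibration}]
Part (1) is in Lemma~\ref{descent}. For (2), fix $q$ and apply Lemma~\ref{positive} with $\eta=1/q$ and $Q=p^e\geq q$. Taking $q$th powers gives $a^q\kappa^q\subseteq\kappa^{Qq}R_Q$. By \eqref{expand}, some $c=\sigma^e(x^\beta a^q)$ is nonzero. For $h\in\kappa$ we get
\[ch=\sigma^e(x^\beta a^qh^Q)\in\sigma^e(\kappa^{Qq}R_{(n+1)Q})\subseteq\kappa^qR_{n+1}.\]
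To make $c_i$ independent of $q$, choose it for the largest $q\leq p^i$ for which such an element exists.

It remains to exclude $s=0$. In that case $\kappa=L$, and by Lemma~\ref{positive} some $R_{Q/6}$ contains a basis $(b_j)$ of $L$ over $L^Q$. Write $Q=p^e$, and let $L_0$ be the field generated by $R_{5/6}$. Take $f\in R_1$ and an integer $0\leq m\leq2Q/3$, and write $f^m=\sum a_j^Qb_j$. Then
\[\sigma^e(b_lf^m)=\sum_ja_j\,\sigma^e(b_lb_j).\]
The left sides lie in $R_{5/6}$. The matrix on the right has entries in $R_{1/3}$, and is invertible because $\sigma^e\neq0$. Thus $a_j\in L_0$. Splitting $Q$ as a sum of two such integers $m$, we obtain
\[f=\sigma^e(f^Q)=\sum_{j,l}a_ja_l'\,\sigma^e(b_jb_l)\in L_0.\]
So $R_{5/6}$ generates $L$, contrary to the choice of $w$.
\end{proof}

\section{$F$-Split Valuations}\label{S-val}

We keep the notation of Theorem~\ref{fibration}, and pass to the limit of the fibres. In order to treat Theorems~\ref{Main2} and~\ref{Main3} together, we allow the filtration to be perturbed.

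\begin{definition}
A \emph{perturbation} is a sequence of valuations $v_i$ of $L_i$ for which there are numbers $\eta_i\geq0$ tending to zero such that
\begin{itemize}
\item $0\leq v_i(f)\leq|f|$ for every nonzero homogeneous $f\in R$; and
\item $A_{\sigma^e\cdot g}(v_i)\leq\eta_i$ for all $e\geq1$ and all $p^e$-admissible $g$.
\end{itemize}
\end{definition}

The trivial valuations form a perturbation. Fix any perturbation, and let $R'_t$ be the span of the homogeneous $f\in R$ with $2|f|-v_i(f)\leq t$. This filtration is multiplicative, and $R_{t/2}\subseteq R'_t\subseteq R_t$. If $q=p^e$ and $g$ is $q$-admissible, then
\begin{equation}\label{shift}
(\sigma^e\cdot g)(R'_t)\subseteq R'_{(t+2|g|)/q+\eta_i}.
\end{equation}

Let $S_t\subseteq L^*$ be the ultraproduct of the spaces $\kappa R'_t$. Let $S=\bigcup_{t\in\R}S_t$, and let $\LL$ be the fraction field of $S$. By Theorem~\ref{fibration},
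\begin{equation}\label{growth}
\dim_{\kappa^*}S_t\leq C(1+t)^s\qquad(t\geq0).
\end{equation}
A sequence $g$ of homogeneous elements is \emph{bounded} if the numbers $|g_i|$ are bounded above and below, and we then write $|g|$ for their limit. It is \emph{admissible} if the $g_i$ are $q$-admissible for one fixed $q$. A bounded admissible $g$ lies in $\LL$, since $J_qg\in S$.

\begin{lemma}
The field $\LL$ is finitely generated over $\kappa^*$ of transcendence degree $s$. It has $p$-basis $x_1,\dots,x_n$ and is preserved by $\sigma$.
\end{lemma}
\begin{proof}
Since $R_1$ generates $L$, the space $S_2$ contains algebraically independent elements $y_1,\dots,y_s$. If $m$ elements of $S_{t_0}$ are linearly independent over $\kappa^*(y)$, then $\dim S_{t_0+2t}\geq m\binom{t+s}{s}$ for all integers $t\geq0$. By \eqref{growth}, $\LL$ is finite over $\kappa^*(y)$. We have $[\kappa^*:\kappa^{*p}]=p^{n-s}$, so $[\LL:\LL^p]=p^n$. The $x_j$ are $p$-independent in $L^*$, and thus form a $p$-basis of $\LL$. Finally, each $\sigma(x^\beta)$ lies in $S$.
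\end{proof}

The next proof combines the conductor argument that extends $p^{-e}$-linear maps to normalisations, for which see \cite{BS}, with Berkovich's use of minimal seminorms \cite{Ber}.

\begin{proposition}\label{exist}
There is a valuation $u$ of $\LL/\kappa^*$ such that
\begin{enumerate}
\item $u\geq-t$ on $S_t$, and $u(G)<0$ for some $G\in S$;
\item $u(\sigma(f))\geq u(f)/p$ for all $f\in\LL$; and
\item $u(g)\geq-2|g|$ for every bounded admissible $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $f\in S$ put
\[\rho(f)=\lim_{j\to\infty}\tfrac1j\inf\{t:f^j\in S_t\},\qquad \tilde S_t=\{f\in S:\rho(f)\leq t\}.\]
By a \emph{gauge} on a ring we mean a function $\nu$ with values in $[-\infty,\infty)$ such that $\nu(0)=-\infty$, $\nu(1)=0$ and
\[\nu(f+g)\leq\max\{\nu(f),\nu(g)\},\quad \nu(fg)\leq\nu(f)+\nu(g),\quad \nu(f^j)=j\nu(f).\]
Then $\rho$ is a gauge on $S$. Consider all pairs $(\theta,\phi)$ of the form
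\[\theta=\sigma^e\cdot g,\qquad\phi(t)=t/q+\gamma,\]
where $q=p^e\geq p$, the element $g$ is bounded and $q$-admissible, and $\gamma>2|g|/q$.

\emph{Step 1: a conductor.} Put $C_0=2(n+1)$ and $C_1=2C_0+1$. Theorem~\ref{fibration}(2), applied to $q^j$, and \eqref{shift} give
\begin{equation}\label{twisted}
\theta^j(cS_t)\subseteq S_{\phi^j(t+C_0)}\qquad(j\geq0).
\end{equation}
In particular $c\in S_{C_0}$. Apply \eqref{twisted} with $\theta=\sigma$ to the identity $cf=\sigma^j(c\cdot c^{p^j-1}f^{p^j})$, taking $j$ large and $\gamma$ small. This gives $c\tilde S_t\subseteq S_{t+C_0+1}$. Hence $\theta^j(c^2\tilde S_t)\subseteq S_{\phi^j(t+C_1)}$ for every pair.

Fix a pair, and let $N_t$ be the sum of the groups $\theta^j(c^2\tilde S_{t'})$ over all $j,t'$ with $\phi^j(t'+C_1)\leq t$. Then
\[c^2\in N_{C_1},\qquad N_t\subseteq S_t,\qquad\tilde S_aN_t\subseteq N_{t+a},\qquad\theta(N_t)\subseteq N_{\phi(t)}.\]
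For $h\in N_t$ and $f\in\tilde S_a$ it follows that
\[h\,\theta(f)=\theta(h^qf)\in\theta(N_{qt+a})\subseteq N_{t+\phi(a)}.\]
By induction,
\begin{equation}\label{almost}
c^2\,\theta(f)^j\in S_{C_1+j\phi(a)}\qquad(f\in\tilde S_a,\ j\geq0).
\end{equation}

\emph{Step 2: localisation.} Choose a finitely generated $\kappa^*$-subalgebra $S'\subseteq S$ that contains $c$ and has fraction field $\LL$. Choose $G\in c^2S'$, transcendental over $\kappa^*$, such that $S'[1/G]$ is regular and $\sigma$ generates its module of $p^{-1}$-linear endomorphisms. This is possible since $s\geq1$.

We claim that $\rho(G)>0$. Otherwise, for any $\delta>0$ and all large $m$, the powers $1,G,\dots,G^m$ lie in $S_{\delta m}$. Completing $G$ to a transcendence basis inside $S$ gives $\dim S_{2\delta m}\geq C'm(\delta m)^{s-1}$, with $C'>0$ independent of $\delta$. For small $\delta$ this contradicts \eqref{growth}.

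The decreasing limit
\[\rho_0(f)=\lim_{m\to\infty}\big(\rho(G^mf)-m\rho(G)\big)\]
is a gauge on $S[1/G]$, with $\rho_0(Gf)=\rho(G)+\rho_0(f)$. By \eqref{almost}, $\theta$ preserves $S[1/G]$ and $\rho_0(\theta(f))\leq\phi(\rho(f))$ for $f\in S$. Apply this to $G^{qm}f$ and let $m$ grow. We find that $\nu=\rho_0$ satisfies
\begin{equation}\label{compatible}
\nu(\theta(f))\leq\phi(\nu(f))\qquad\text{for all pairs and all }f\in S[1/G].
\end{equation}

\emph{Step 3: a minimal gauge.} By Zorn's lemma there is a minimal gauge $\nu\leq\rho_0$ satisfying \eqref{compatible}. Suppose that $\nu(h)>-\infty$. Then
\[f\mapsto\lim_{m\to\infty}\big(\nu(h^mf)-m\nu(h)\big)\]
is a gauge bounded above by $\nu$. It satisfies \eqref{compatible}, because $h^m\theta(f)=\theta(h^{qm}f)$. So it equals $\nu$, and consequently $\nu(hf)=\nu(h)+\nu(f)$.

The set $\{\nu=-\infty\}$ is a proper ideal preserved by $\sigma$. If it were nonzero, it would contain a nonzero $f\in S'[1/G]$. An $F$-finite regular domain is strongly $F$-regular, so $\sigma^j(hf)=1$ for some $j$ and some $h\in S'[1/G]$, a contradiction.

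Thus $u=-\nu$ extends to a valuation of $\LL$. We have $u\geq-t$ on $S_t$, so $u$ is trivial on $\kappa^*$. The inequalities $\nu(G^{\pm1})\leq\pm\rho(G)$ give $u(G)=-\rho(G)<0$. Clearing denominators by $q$th powers and letting $\gamma$ decrease, \eqref{compatible} becomes
\[u(\sigma^e(gf))\geq(u(f)-2|g|)/q\qquad(f\in\LL).\]
Take $g=1$ and $e=1$ to obtain (2), and $f=g^{-1}$ to obtain (3).
\end{proof}

We next use the identity $\sigma(1)=1$ in place of resolution of singularities. The connection between Frobenius and Abhyankar's inequality goes back to Datta and Smith \cite{DS}.

\begin{proposition}\label{abhyankar}
The rational rank and the residual transcendence degree of $u$ over $\kappa^*$ add up to $s$.
\end{proposition}
\begin{proof}
Let $\Gamma_u$ be the value group and $k_u$ the residue field, and put
\[m=[\Gamma_u:p\Gamma_u]\,[k_u:k_u^p]\leq p^n.\]
Multiplying representatives of $\Gamma_u/p\Gamma_u$ by lifts of a basis of $k_u/k_u^p$ gives elements $b_1,\dots,b_m\in\LL$. Every nonzero element of $\LL$ agrees with some $\sum a_j^pb_j$ up to a term of larger value.

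For $f\neq0$, write $f^{p-1}=\sum a_j^pb_j+h$ with $u(h)>(p-1)u(f)$. Then
\[f=\sigma(f^p)=\sum a_j\sigma(b_jf)+\sigma(hf),\]
and $u(\sigma(hf))>u(f)$ by Proposition~\ref{exist}(2). So $f\mapsto(\sigma(b_jf))_j$ is injective.

Let $H$ be an ample Cartier divisor on a normal projective model of $\LL/\kappa^*$. There is a divisor $H_0$ such that each $\sigma\cdot b_j$ maps $H^0(ptH)$ into $H^0(tH+H_0)$ for all integers $t$. Counting dimensions, and allowing for the Frobenius twist on $\kappa^*$, we get
\[p^{n-s}\,h^0(ptH)\leq m\,h^0(tH+H_0).\]
Letting $t$ grow gives $m\geq p^n$. On the other hand, if $u$ has rational rank $a$ and residual transcendence degree $b$, then $m\leq p^a\,p^{n-s+b}$. Thus $a+b\geq s$, and the reverse is Abhyankar's inequality.
\end{proof}

\begin{proposition}\label{approximate}
For every $\delta>0$ there are a number $\lambda\geq1$, a $\Z$-valued valuation $E$ of $\LL$, and $\Z$-valued divisorial valuations $E_i$ of $L_i$, trivial on $\kappa_i$, such that
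\begin{enumerate}
\item $|E(f)-\lambda u(f)|\leq\delta t$ for all $t\geq1$ and $0\neq f\in S_t$;
\item for each $f\in\LL^\times$ we have $E_i(f_i)=E(f)$ for almost all $i$; and
\item $A_\sigma(E_i)=0$ for almost all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition~\ref{abhyankar} and Theorem~\ref{LU}, $u$ dominates a regular local ring $O$ with parameters $y_1,\dots,y_a$ of independent values. Every nonzero element of $O$ is a finite sum of units times distinct monomials in these parameters. Hence $u$ is the monomial valuation with weights $u(y_j)$.

Adjoin lifts of a $p$-basis of the residue field to obtain a $p$-basis $y=(y_1,\dots,y_n)$ of $O$. It is adapted to every monomial valuation with positive weights, as the associated graded ring is a polynomial ring over the residue field. Write $\sigma=\theta_y\cdot g$ with $g\in\LL^\times$. Proposition~\ref{exist}(2) and $\sigma(1)=1$ give $A_\sigma(u)=0$. So $u(g)=0$ by Lemma~\ref{disc}.

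Let $0<\delta'<1$. Dirichlet's theorem provides positive integers $\lambda,\xi_1,\dots,\xi_a$ with $|\xi_j-\lambda u(y_j)|\leq\delta'u(y_j)$. Let $E$ be the monomial valuation with weights $\xi_j$. Then
\[|E(f)-\lambda u(f)|\leq\delta'u(f)\qquad(0\neq f\in O).\]
Take a normal projective model of $\LL/\kappa^*$ having $O$ as a local ring. By \eqref{generate}, there is a divisor $H$ on it with $S_m\subseteq H^0(mH)$ for all integers $m\geq1$. Choose $0\neq h\in O$ with $h^mH^0(mH)\subseteq O$ for all $m$. The multiplicities of members of $|mH|$ at $O$ grow at most linearly in $m$. So there is $C'$, independent of $\delta'$, with $u(h^mf)\leq C'm$ for $0\neq f\in S_m$. Applying the displayed inequality to $h^mf$ and to $h^m$ proves (1) once $\delta'$ is small. For small $\delta'$ we also have $|E(g)|<1$, and so $E(g)=0$.

It remains to spread out. Write $O=(\kappa^*[T]/\fp)_\fq$, for primes $\fp\subseteq\fq$ in a polynomial ring. We may include among the generators $T$ the $y_j$, the element $h$, and a basis of $h^2S_2$. Their components then generate the field $L_i$ over $\kappa_i$. By Theorem~\ref{transfer}, for almost all $i$ the ideals $\fp_i\subseteq\fq_i$ are primes of the same heights as $\fp\subseteq\fq$. Comparing dimensions shows that $\fp_i$ is the kernel of $\kappa_i[T]\to L_i$. Thus $O_i=(\kappa_i[T]/\fp_i)_{\fq_i}$ is a local ring of dimension $a$ with fraction field $L_i$.

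Finitely many identities express that $y_1,\dots,y_a$ generate the maximal ideal of $O$. Finitely many more express that the generators $T$ and a $p$-basis of $\kappa^*$ lie in $O^p[y]$. All of them hold in $O_i$ for almost all $i$. Hence $O_i$ is regular with parameters $y_1,\dots,y_a$ and $p$-basis $y$. Let $E_i$ be its monomial valuation with weights $\xi_j$. It is divisorial, and $y$ is adapted to it.

An expression of an element of $O$ as a finite sum of units times monomials also holds in almost all $O_i$, which proves (2). The identity $\sigma=\theta_y\cdot g$ can be checked on the $p^n$ monomials $y^\beta$, so it holds on almost all $L_i$. Therefore $A_\sigma(E_i)=-E_i(g_i)/(p-1)=0$.
\end{proof}

\section{Weak BAB}\label{S-BAB}

We now compare $u$ with the boundary $B$. The conclusion is that $u$ detects only the grading of $R$.

\begin{theorem}\label{rigid}
For any sequence $(X_i,D_i)$ as above, the integers $w_i$ are bounded. Moreover, for any perturbation, there is $\gamma\in\R$ such that the valuation of Proposition~\ref{exist} satisfies $u(f)=-\gamma|f|$ for every bounded sequence $f$ of nonzero homogeneous elements of $R$.
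\end{theorem}
\begin{proof}
Fix a perturbation, for instance the trivial one. Take $0<\delta<\epsilon/(16(n+1))$, and let $\lambda,E,E_i$ be as in Proposition~\ref{approximate}. We take $\delta$ small enough to ensure that $E(G)<0$.

We claim that $E_i$ is trivial on $K_i$ for almost all $i$. Suppose not. For each $q$, Lemma~\ref{boundary} and Proposition~\ref{approximate}(2),(3) give a bounded $q$-admissible $g$ with $0\leq|g|\leq n+1$ and
\[E(g)\leq-\epsilon q/2+|E(J)|+\sum_j|E(x_j)|.\]
Both $J_q$ and $J_qg$ lie in $S_{2(n+1)q}$. So Propositions~\ref{approximate}(1) and~\ref{exist}(3) give
\[E(g)\geq\lambda u(g)-4(n+1)q\delta\geq-2\lambda(n+1)-\epsilon q/4.\]
As $E$ and $\lambda$ do not depend on $q$, these bounds are incompatible for large $q$. This proves the claim.

Hence $E_i(f)=E_i(z)\deg f$ for homogeneous $f$. If $E_i(z)=0$ for almost all $i$, then $E_i\geq0$ on $\kappa R$, which contradicts $E(G)<0$. So $E_i(z)$ is a nonzero integer. By minimality of $w_i$ there is a nonzero $f_i\in R$, homogeneous of degree $w_i$. These define an element $f\in S_2$, and
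\[w_i\leq|E_i(f_i)|=|E(f)|\]
for almost all $i$. Thus $w_i$ is bounded.

Finally, on bounded homogeneous elements of $R$, the valuation $E$ is a constant multiple of $|\cdot|$. Since $E/\lambda$ converges pointwise to $u$ as $\delta\to0$, the same is true of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main3}]
Take $D=-K_X$. Let $v$ be a divisorial valuation of $K$ whose centre meets the locus where $K_X$ is $\Q$-Cartier, and put
\[T(v)=\sup\{v(\Gamma):0\leq\Gamma\sim_\Q-K_X\}<\infty.\]
We have $A_X(v)\geq A_{X,B}(v)>0$. If the theorem fails, there is a sequence of such $X$ and $v$ with $A_X(v)/T(v)\to0$.

Extend $v$ to $L$ by $v(\sum f_mz^m)=\min_m(v(f_m)+m\,v(D))$. Then $0\leq v(f)\leq T(v)\deg f$ for nonzero homogeneous $f\in R$. Working one degree at a time shows that $A_\sigma(v)=A_{X,\Delta}(v)$.

Let $g_\Delta\in R$ be an element of degree $p-1$ with divisor $(p-1)\Delta$, and put $\Phi=\sigma\cdot g_\Delta^{-1}$. By Lemma~\ref{disc},
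\[A_\Phi(v)=A_{X,\Delta}(v)+v(\Delta)=A_X(v).\]
If $q=p^e$ and $g$ is $q$-admissible, then $h=g\,g_\Delta^{(q-1)/(p-1)}$ lies in $R$ and $\sigma^e\cdot g=\Phi^e\cdot h$. Therefore $A_{\sigma^e\cdot g}(v)\leq A_X(v)$. It follows that the valuations $v_i=v/(wT(v))$ form a perturbation, with $\eta_i=A_X(v)/(wT(v))$.

Let $u$ and $\gamma$ be as in Theorem~\ref{rigid}. As $w$ is bounded, the limit $|g_\Delta|$ of $(p-1)/w$ is positive. The element $g_\Delta^{-1}$ is $p$-admissible, so Proposition~\ref{exist}(3) gives
\[\gamma|g_\Delta|=u(g_\Delta^{-1})\geq2|g_\Delta|.\]
Hence $\gamma\geq2$.

On the other hand, the definition of $T(v)$ gives a homogeneous $h\in R$ with $v_i(h)\geq|h|/2>0$. Take $Q=p^e\geq|h|$ with $e\geq1$, and put $j=\lceil4Q/|h|\rceil$. By \eqref{expand}, some $f=\sigma^e(x^\beta h^j)$ is nonzero. It is a homogeneous element of $R$ with $|f|\leq n+5$ and $v_i(f)\geq2-\eta_i$. In the limit, Proposition~\ref{exist}(1) yields
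\[-\gamma|f|=u(f)\geq-2|f|+1.\]
This is impossible when $\gamma\geq2$.
\end{proof}

\begin{corollary}\label{volume}
If $X\in\cS$, then $\Vol(-K_X)\leq(d/\alpha)^d$.
\end{corollary}
\begin{proof}
Otherwise $-K_X$ is big, and counting sections gives $0\leq\Gamma\sim_\Q-K_X$ of multiplicity greater than $d/\alpha$ at a smooth point. Blowing up this point shows that $(X,\alpha\Gamma)$ is not lc there, contrary to Theorem~\ref{Main3}.
\end{proof}

\section{Birational Boundedness}\label{S-res}

The remaining statements of the introduction now follow quickly.

\begin{proof}[Proof of Theorem~\ref{Main2}]
By Theorem~\ref{rigid}, there is no sequence with $w_i\to\infty$. So $w$ is bounded in terms of $d$, $\epsilon$ and $p$.

The field $L$ is generated by homogeneous elements $f_j\in R$ of degrees $1\leq d_j\leq w$, and these degrees have greatest common divisor one. Hence there are monomials $a,b$ in the $f_j$, of degrees bounded in terms of $w$, with $\deg a=\deg b+1$. The functions $f_j(b/a)^{d_j}$ lie in $K$, and together with $a/b$ they generate $L$. As $a/b$ is transcendental over $K$, these functions generate $K$. For every integer $l\geq w$,
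\[f_j(b/a)^{d_j}=\frac{f_j\,b^{d_j}a^{l-d_j}}{a^l}\]
is a ratio of two sections of $(l\deg a)D$. So $|mD|$ is birational whenever $w\deg a$ divides $m$. There are finitely many possibilities for $w\deg a$, and we take $m$ to be a common multiple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
The volume bound is Corollary~\ref{volume}. By Theorem~\ref{Main2}, the system $|-mK_X|$ maps $X$ birationally onto a variety of degree at most $(md/\alpha)^d$, which gives birational boundedness. If $-(K_X+B)$ is big and nef, then $-K_X$ is big, so the log Fano case is included.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Threefolds}]
By \cite[Theorem 1.1]{Sti}, each such threefold is birational either to a member of a fixed bounded family, or to a terminal $F$-split Fano threefold of Picard number one. The latter belong to $\mathcal S_{3,1,p}$, so they are birationally bounded by Theorem~\ref{Main}.
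\end{proof}

\begin{thebibliography}{vdDS84}

\bibitem[Ale94]{Ale} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).

\bibitem[Ber90]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[BS13]{BS} M.~Blickle and K.~Schwede, \emph{$p^{-1}$-linear maps in algebra and geometry}, in Commutative Algebra, Springer, 2013.

\bibitem[BB92]{BB} A.~Borisov and L.~Borisov, \emph{Singular toric Fano varieties}, Mat. Sb. \textbf{183} (1992).

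\bibitem[Can17]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[Cut22]{Cut} S.~D.~Cutkosky, \emph{Local uniformization of Abhyankar valuations}, Michigan Math. J. \textbf{71} (2022).

\bibitem[Das18]{Das} O.~Das, \emph{On the boundedness of anti-canonical volumes of singular Fano $3$-folds in characteristic $p>5$}, arXiv preprint, 2018.

\bibitem[DS16]{DS} R.~Datta and K.~E.~Smith, \emph{Frobenius and valuation rings}, Algebra Number Theory \textbf{10} (2016); correction, \textbf{11} (2017).

\bibitem[vdDS84]{vdDS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).

\bibitem[EKL95]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[HY03]{HY} N.~Hara and K.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003).

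\bibitem[HK03]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Jia26]{Jia} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[LZ91]{LZ} J.~Lagarias and G.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991).

\bibitem[Liu26]{Liu} J.~Liu, \emph{Boundedness of Fano threefolds in large characteristic}, I--III, preprints, 2026, as cited in \cite{Jia}.

\bibitem[Luo26]{Luo} H.~Luo, \emph{Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

\bibitem[Sti20]{Sti} L.~Stigant, \emph{On the boundedness of globally $F$-split varieties}, arXiv preprint, 2020.

\bibitem[Tan24]{Tan} H.~Tanaka, \emph{Boundedness of regular del Pezzo surfaces over imperfect fields}, Manuscripta Math. \textbf{174} (2024).

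\bibitem[Zhu]{Zhu} Z.~Zhuang, \emph{Weak boundedness of Fano threefolds with large Seshadri constants in characteristic $p>5$}, arXiv preprint.

\end{thebibliography}
\end{document}
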